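\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\gw}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\N}{\nabla}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\IP}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Maximal existence for pluriclosed flow]{Pluriclosed flow, weighted scalar curvature, and maximal existence on non-K\"ahler surfaces}
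\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Streets--Tian maximal existence conjecture for pluriclosed flow on every compact complex surface whose minimal model is not of class VII with $b_2>0$. In particular, every solution on a Hopf surface is immortal. The proof rests on an extension criterion, valid in all dimensions, which asks only for control of the torsion of one fixed reference metric. This criterion contains the known existence theorems for nonpositively curved and for K\"ahler backgrounds. It follows from the maximum principle, applied to a weighted scalar curvature twisted by the $1$-form potential of the flow. On the remaining surfaces we rule out finite time volume collapse and reduce the conjecture to a lower bound for a single function.
\end{abstract}


\maketitle

\section{Introduction}

\subsection{Maximal existence on complex surfaces}

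Let $(M^{2n},J)$ be a compact connected complex manifold. A Hermitian metric $g$ with fundamental form $\gw$ is \emph{pluriclosed} if $\del\delb\gw=0$. Streets and Tian \cite{ST1} introduced the \emph{pluriclosed flow}
\begin{align}\label{PCF}
\frac{\del}{\del t}\gw=\del\del^*_g\gw+\delb\delb^*_g\gw+\ii\,\del\delb\log\det g
\end{align}
of such metrics. Fix a Hermitian metric $h$, put $\rho=-\ii\,\del\delb\log\det h$, and let $c_1$ be the class of $\rho$ in Aeppli cohomology. Along the flow $[\gw_t]=[\gw_0]-tc_1$. So if $\PP$ is the open convex cone of Aeppli classes containing a pluriclosed metric, no solution survives beyond
\begin{align*}
\tau^*=\sup\{t>0\ |\ [\gw_0]-tc_1\in\PP\}.
\end{align*}

\begin{conj}[{\cite[Conjecture 5.2]{ST2}}]\label{conj}
The solution of \eqref{PCF} with initial metric $\gw_0$ is smooth on $[0,\tau^*)$.
\end{conj}

Streets \cite[Theorem 1.1]{S16} proved this when $M$ carries a Hermitian metric of nonpositive bisectional curvature, and Lee and Streets \cite{LS} weakened the curvature assumption. Very recently Streets \cite{S26} proved it on all K\"ahler manifolds, together with convergence when $c_1<0$ or $c_1=0$. Among non-K\"ahler manifolds the conjecture is known on Bismut-flat backgrounds such as the standard Hopf surfaces, and on minimal non-K\"ahler surfaces of nonnegative Kodaira dimension \cite{GJS}. It is also known on Oeljeklaus--Toma manifolds \cite{SW}, and on certain solvmanifolds and torus bundles \cite{FSV}. These non-K\"ahler results all use a background metric with special curvature, and all have $\tau^*=\infty$. Our main theorem needs no such metric.

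\begin{thm}\label{main}
Let $M$ be a compact complex surface whose minimal model is not a surface of class \emph{VII} with $b_2>0$. Then Conjecture \ref{conj} holds for every pluriclosed metric $\gw_0$ on $M$. If $M$ is not K\"ahler, the maximal existence time equals
\begin{align}\label{taustar}
\tau^*=\frac1{2\pi}\inf\left\{\int_E\gw_0\ \Big|\ E\subset M\text{ is a $(-1)$-curve}\right\},
\end{align}
where $\inf\emptyset=\infty$.
\end{thm}

The K\"ahler case is contained in \cite{S26}. To our knowledge the theorem is new for every nonminimal non-K\"ahler surface that it covers. It also removes all restrictions on the surface and on the initial metric in the Hopf case.

\begin{cor}
On any Hopf surface, primary or secondary, diagonal or not, every solution of pluriclosed flow exists on $[0,\infty)$.
\end{cor}

\subsection{An extension criterion in all dimensions}

Let $T$ be the Chern torsion of $g_t$, and let $\square=\del_t-g^{\bar ji}\del_i\del_{\bar j}$. We use the dilaton $\psi\geq0$ of \cite{S23} and the associated weighted volume ratio $w$:
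\begin{align}\label{dilaton}
\square\psi=\tfrac12|T|^2,\quad\psi|_{t=0}=0,\qquad\qquad w=\log\frac{\det g}{\det h}-2\psi .
\end{align}

\begin{thm}\label{criterion}
Let $g_t$ solve pluriclosed flow on $M^{2n}\times[0,\tau)$, with $\tau<\infty$. Suppose that $[\gw_0]-\tau c_1$ contains a pluriclosed metric $\hat\gw$ such that, for some constant $C$,
\begin{align}\label{hyp}
|\del\hat\gw|^2_{g_t}\leq C\left(1+e^{-2\psi}\tr_{g_t}h\right)\qquad\text{on }M\times[0,\tau).
\end{align}
Then the solution extends smoothly past $\tau$.
\end{thm}

In particular, if the flow becomes singular before $\tau^*$, then the torsion of \emph{every} fixed metric in the limiting class is unbounded with respect to $g_t$.

Call a differential form \emph{controlled} if it is a finite sum of wedge products whose factors are smooth functions, holomorphic forms, antiholomorphic forms, or pullbacks of smooth forms by holomorphic maps into compact Hermitian manifolds of nonpositive bisectional curvature.

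\begin{cor}\label{controlled}
Suppose that for each $0<t<\tau^*$ the class $[\gw_0]-tc_1$ contains a pluriclosed metric $\hat\gw$ for which $\del\hat\gw$ is controlled. Then Conjecture \ref{conj} holds for $\gw_0$.
\end{cor}

If $M$ itself has a metric of nonpositive bisectional curvature, then every form is controlled, and we recover the existence statement of \cite[Theorem 1.1]{S16}. If $M$ is K\"ahler, then every class in $\PP$ contains a K\"ahler metric \cite[Lemma 2.1]{S26}, and we recover \cite[Theorem 1.1]{S26}. Remark \ref{example} gives examples of neither type in every dimension $n\geq3$.

\subsection{The remaining surfaces}

We do not prove Conjecture \ref{conj} in general, and on surfaces one case stays open: minimal class VII surfaces with $b_2>0$, and their blowups. According to the recently announced proof of the global spherical shell conjecture \cite{OAI}, which we do not use, these are the Kato surfaces and their blowups. The following theorem applies to them as well.

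\begin{thm}\label{general}
Let $M$ be any non-K\"ahler compact complex surface, and let $g_t$ solve pluriclosed flow on $[0,\tau)$, with $\tau<\infty$.
\begin{enumerate}
\item There is a constant $C$ such that $C^{-1}\leq\Vol(g_t)\leq C$ and $\int_M|T|^2\,dV_{g_t}\leq C$ for all $t<\tau$.
\item Let $D\subset M$ be a curve, possibly empty or reducible, with negative definite intersection matrix. If $\tau<\tau^*$, and $w$ is bounded below on $K\times[0,\tau)$ for each compact $K\subset M\setminus D$, then the solution extends smoothly past $\tau$.
\end{enumerate}
\end{thm}

\subsection{A priori estimates}

In \cite{S16} the flow is split into equations for a $(1,0)$-form $\beta$ and a function $f$, and existence comes down to an upper bound for $f$. The proof in \cite{S26} obtains exponential integrability of $f$ from a Green's function estimate, and then applies Moser iteration. It relies on uniform bounds for $|\beta|$ and $\psi$, and both come from the closedness of the reference metric.

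We bound $f$ pointwise instead. Streets \cite{S23} showed that the scalar curvature weighted by $\psi$ is a supersolution of the heat equation. We twist this quantity by a large multiple $\gl\beta$ and compute its evolution exactly (Proposition \ref{key}). The reference torsion enters through a single term, without derivatives. Under \eqref{hyp} we find that $\del_tf\leq-\gl^{-1}\del_tw$ up to errors which Gronwall's inequality absorbs, and this can be integrated in time at a fixed point of $M$. On a surface, \eqref{hyp} follows from a lower bound for $w$ on the support of $\del\hat\gw$. We obtain that bound by applying Proposition \ref{key} a second time, now twisting by a primitive of the first Chern form.

The argument has several antecedents. Bamler and Zhang \cite{BZ} used scalar curvature to control the Laplacian of a heat solution along Ricci flow. The twisted quantity is a complex relative of the scalar curvature attached to a general divergence operator on a Courant algebroid; see \cite{SSV}. The function $w$, and the relation between $\del_tw$ and the weighted scalar curvature, appear in \cite{S26}.

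\S\ref{bck} fixes notation and recalls two known estimates. In \S\ref{evol} we derive the differential identity. Theorem \ref{criterion} and Corollary \ref{controlled} are proved in \S\ref{ext}, and Theorems \ref{general} and \ref{main} in \S\ref{surf}.

\section{Background}\label{bck}

\subsection{The flow in coordinates}

We identify a real form $\ii A_{i\bar j}dz^i\wedge d\bar z^j$ with the Hermitian matrix $A$. Commas denote coordinate derivatives and dots denote time derivatives. Unless indicated otherwise, norms and Hermitian products are those of $g=g_t$, summed over all indices. Formulas with repeated lower indices are written at a point where $g_{i\bar j}=\delta_{ij}$. On functions $\Delta=g^{\bar ji}\del_i\del_{\bar j}$, so that $\square=\del_t-\Delta$.

For a $(1,0)$-form $\xi$, and a tensor $\Theta_{ik\bar l}$ which is skew in $i,k$, put
\begin{gather*}
(\bar\N\xi)_{i\bar j}=\xi_{i,\bar j},\qquad \delta\xi=g^{\bar ji}\xi_{i,\bar j},\qquad(\HH\xi)_{i\bar j}=\xi_{i,\bar j}+\overline{\xi_{j,\bar i}},\\
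B(\xi)_{ik\bar l}=\xi_{k,i\bar l}-\xi_{i,k\bar l},\qquad(\Lambda\Theta)_i=g^{\bar lk}\Theta_{ik\bar l}.
\end{gather*}
As a form, $\HH\xi=\ii(\del\bar\xi-\delb\xi)$. Thus a real $(1,1)$-form is trivial in Aeppli cohomology exactly when it equals $\HH\xi$ for some $\xi$. It is $d$-exact exactly when $\xi$ can be chosen with $\del\xi=0$. For a complex valued function $p$,
\begin{align*}
\delta\del p=\Delta p,\qquad B(\del p)=0,\qquad\HH(\del p)=2\ii\,\del\delb\Rea p.
\end{align*}
Set
\begin{align*}
T_{ik\bar l}=g_{k\bar l,i}-g_{i\bar l,k},\qquad\theta=\Lambda T,\qquad q=\tfrac12|T|^2,\qquad u=\log\frac{\det g}{\det h}.
\end{align*}
Replacing $g$ by $g+\HH\xi$ changes $T$ to $T+B(\xi)$. Since $\delb^*\gw=\ii\,\theta$, equation \eqref{PCF} reads
\begin{align}\label{flow}
\dot\gw=\ii\,\del\delb u-\rho-\HH\theta,\qquad\text{and hence}\qquad\dot T=-B(\theta).
\end{align}
Equivalently \cite{ST1}, $\dot g=-S+Q$, where $S$ is the trace of the Chern curvature over its form indices and $Q_{i\bar j}=T_{ik\bar l}\overline{T_{jk\bar l}}$.

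\begin{lemma}\label{basic}
One has $\delta\theta=-q$. Moreover, with $\zeta=\theta-\del\psi$,
\begin{align}\label{weq}
\square u=2q-\tr_g\rho,\qquad\square w=-\tr_g\rho,\qquad\dot\gw=\ii\,\del\delb w-\rho-\HH\zeta .
\end{align}
\end{lemma}

\begin{proof}
The pluriclosed condition says that $T_{ik\bar l,\bar j}$ is symmetric in $\bar l,\bar j$. It is skew in $i,k$, so $g^{\bar ji}g^{\bar lk}T_{ik\bar l,\bar j}=0$. Therefore
\begin{align*}
\delta\theta=g^{\bar ji}(\del_{\bar j}g^{\bar lk})T_{ik\bar l}=-\overline{g_{k\bar l,i}}\,T_{ik\bar l}=-\tfrac12|T|^2 .
\end{align*}
The first equation of \eqref{weq} is the trace of \eqref{flow}. The other two follow from $w=u-2\psi$ and $\square\psi=q$.
\end{proof}

\subsection{Reduction to a scalar estimate}

Let $F\geq0$ be the solution of
\begin{align*}
\square F=\tr_gh,\qquad F|_{t=0}=0.
\end{align*}

\begin{lemma}\label{schwarz}
There is a constant $C_1$, depending only on $g_0$ and $h$, such that
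\begin{align*}
\log\left(\tr_gh+\tr_hg\right)+|u|+|w|+\psi\leq C_1(1+F).
\end{align*}
\end{lemma}

\begin{proof}
We use the following form of the flow, due to Garcia-Fernandez, Jordan and Streets \cite{GJS}. There is a fixed holomorphic structure on $T^{1,0}\oplus T^*_{1,0}$, and a family of Hermitian metrics $G_t$ on this bundle, such that
\begin{align*}
G^{-1}\dot G=-\ii\,\tr_{\gw_t}\Omega^{G}.
\end{align*}
Here $\Omega^G$ is the Chern curvature. The diagonal blocks of $G$ are $g^{-1}$ and a matrix which is at least $g$; these are the Born--Infeld metrics of \cite{S16}. The standard trace inequality for the Hermitian Yang--Mills flow (see \cite[Lemma 3.1]{Simpson}, and the Schwarz lemma of \cite{GJS}) gives
\begin{align*}
\square\log\tr_{G_0}G\leq\big|\tr_{\gw_t}\Omega^{G_0}\big|_{G_0}\leq C\tr_gh.
\end{align*}
Since $\tr_gh+\tr_hg\leq C\tr_{G_0}G$, the maximum principle bounds the first term in the statement, and hence $|u|$. The bound for $|w|$ follows from $|\square w|\leq C\tr_gh$. Finally $2\psi=u-w$.
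\end{proof}

\begin{thm}[{\cite[Theorems 1.7 and 1.8]{S16}}]\label{regularity}
Let $g_t$ solve pluriclosed flow on $[0,\tau)$, with $\tau<\tau^*$. If $g_t\geq ch$ for some constant $c>0$, then the solution extends smoothly past $\tau$.
\end{thm}

By Lemma \ref{schwarz}, it therefore suffices to bound $F$.

\section{The twisted scalar curvature}\label{evol}

\subsection{Evolution of \texorpdfstring{$1$}{1}-forms}

Let $\N$ be the $(1,0)$ part of the Chern connection. For a $(1,0)$-form $\xi$ define
\begin{align*}
\LL\xi=\del\delta\xi-\Lambda B(\xi),\qquad(D\xi)_{p\bar l}=\xi_{p,\bar l}+\overline{T_{il\bar p}}\,\xi_i .
\end{align*}
Note that $\LL\del p=\del\Delta p$ for functions $p$. The following formula is known (see \cite[Lemma 4.3]{S16} and \cite{S26}). We include the proof because the exact form of $D$ matters below.

\begin{lemma}\label{bochner}
Along pluriclosed flow, every family of $(1,0)$-forms satisfies
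\begin{align*}
\square|\xi|^2=-|\N\xi|^2-|D\xi|^2+2\Rea\IP{\dot\xi-\LL\xi,\xi}.
\end{align*}
\end{lemma}

\begin{proof}
Put $\Delta\xi=g^{\bar lk}\N_k\N_{\bar l}\xi$. Commuting derivatives in $\Delta|\xi|^2$ produces a term $S(\xi,\xi)$, which cancels against the one coming from $\dot g=-S+Q$. Hence
\begin{align*}
\square|\xi|^2=-|\N\xi|^2-|\bar\N\xi|^2-\sum_{l,p}\big|\overline{T_{il\bar p}}\,\xi_i\big|^2+2\Rea\IP{\dot\xi-\Delta\xi,\xi}.
\end{align*}
In coordinates,
\begin{align*}
(\LL\xi)_i=\xi_{i,l\bar l}-g_{l\bar p,i}\,\xi_{p,\bar l},\qquad(\Delta\xi)_i=\xi_{i,l\bar l}-g_{i\bar p,l}\,\xi_{p,\bar l}.
\end{align*}
So $(\LL\xi-\Delta\xi)_i=-T_{il\bar p}\,\xi_{p,\bar l}$, and this supplies the cross term in $-|D\xi|^2$.
\end{proof}

We will use solutions of
\begin{align}\label{xiflow}
\dot\xi=\del\delta\xi+a\theta,\qquad a\in\mathbb R\text{ constant}.
\end{align}

\begin{lemma}\label{xilemma}
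Given $\xi_r$ at a time $r$, equation \eqref{xiflow} has a smooth solution for as long as $g_t$ exists. The tensor $\Theta=aT+B(\xi)$ is independent of time, and
\begin{align*}
\dot\xi=\LL\xi+\Lambda\Theta,\qquad\square\,\delta\xi=-\IP{\bar\N\xi,\dot g}-aq .
\end{align*}
\end{lemma}

\begin{proof}
Put $\xi'=\xi_r+a\int_r^t\theta\,ds$, and solve the scalar heat equation $\square p=\delta\xi'$ with $p|_{t=r}=0$. Then $\xi=\xi'+\del p$ satisfies $\dot p=\delta\xi$, and so it solves \eqref{xiflow}.

By \eqref{flow}, $\dot\Theta=-aB(\theta)+aB(\theta)=0$. The definition of $\LL$ gives $\dot\xi-\LL\xi=a\theta+\Lambda B(\xi)=\Lambda\Theta$. Finally, by Lemma \ref{basic},
\begin{align*}
\del_t\,\delta\xi=-\IP{\bar\N\xi,\dot g}+\delta\dot\xi=-\IP{\bar\N\xi,\dot g}+\Delta\delta\xi-aq. &\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{zetalemma}
One has
\begin{align*}
(\dot\zeta-\LL\zeta)_i=-\dot g_{p\bar l}\,T_{il\bar p},\qquad\square(-\dot w)=|\dot g|^2+2\Rea\IP{\bar\N\zeta,\dot g}.
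\end{align*}
\end{lemma}

\begin{proof}
Differentiate $\theta=\Lambda T$ in time and use \eqref{flow}. This gives
\begin{align*}
\dot\theta_i=-\dot g_{p\bar l}T_{il\bar p}-(\Lambda B(\theta))_i .
\end{align*}
Since $\delta\theta=-q$, we have $-\Lambda B(\theta)=\LL\theta+\del q$. Subtracting $\del\dot\psi=\LL\del\psi+\del q$ proves the first identity.

Next let $A=\ii\,\del\delb w-\rho$. By \eqref{weq}, $\dot w=\tr_gA$ and $A=\dot g+\HH\zeta$. Also $\dot A=\ii\,\del\delb\dot w$. Thus
\begin{align*}
\square\dot w=-\IP{A,\dot g}=-|\dot g|^2-2\Rea\IP{\bar\N\zeta,\dot g}. &\qedhere
\end{align*}
\end{proof}

\subsection{The differential identity}

For a solution $\xi$ of \eqref{xiflow} define
\begin{align}\label{Rdef}
R_\xi=-\dot w-2\Rea\delta\xi-|\zeta+\xi|^2 .
\end{align}
For $\xi=0$ this is one half of the weighted scalar curvature of \cite{S23}; see \cite[\S2]{S26}.

\begin{prop}\label{key}
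Let $\xi$ solve \eqref{xiflow}, and put $Z=\zeta+\xi$ and $\Theta=aT+B(\xi)$. Then
\begin{align*}
\square R_\xi=|\dot g+DZ|^2+|\N Z|^2+2aq-2\Rea\IP{\Lambda\Theta,Z}.
\end{align*}
\end{prop}

\begin{proof}
By Lemmas \ref{xilemma} and \ref{zetalemma},
\begin{align}\label{key1}
\square\left(-\dot w-2\Rea\delta\xi\right)=|\dot g|^2+2\Rea\IP{\bar\N Z,\dot g}+2aq .
\end{align}
The same lemmas give $(\dot Z-\LL Z)_i=-\dot g_{p\bar l}T_{il\bar p}+(\Lambda\Theta)_i$. By the definition of $D$,
\begin{align*}
\Rea\left(\dot g_{p\bar l}T_{il\bar p}\overline{Z_i}\right)=\Rea\IP{DZ-\bar\N Z,\dot g}.
\end{align*}
Lemma \ref{bochner} therefore yields
\begin{align}\label{key2}
-\square|Z|^2=|\N Z|^2+|DZ|^2+2\Rea\IP{DZ-\bar\N Z,\dot g}-2\Rea\IP{\Lambda\Theta,Z}.
\end{align}
Now add \eqref{key1} and \eqref{key2}.
\end{proof}

The first consequence holds in every dimension.

\begin{prop}\label{exact}
Let $g_t$ solve pluriclosed flow on $[0,\tau)$, with $\tau<\infty$, and let $\gamma$ be a real $d$-exact $(1,1)$-form. Let $v$ solve $\square v=\tr_g\gamma$ with $v|_{t=0}=0$. Then there is a constant $C$ such that
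\begin{align*}
2|v|\leq C-w\qquad\text{on }M\times[0,\tau).
\end{align*}
Moreover $\gamma+\ii\,\del\delb v=\HH\xi$ for a family $\xi$ with $\del\xi=0$ and $|\xi|\leq C$.
\end{prop}

\begin{proof}
Write $\gamma=\HH\xi_0$ with $\del\xi_0=0$, and solve \eqref{xiflow} with $a=0$. As in Lemma \ref{xilemma}, $\xi=\xi_0+\del p$ with $\square p=\delta\xi_0$. Hence $v=2\Rea p$, and
\begin{align*}
\del\xi=0,\qquad\HH\xi=\gamma+\ii\,\del\delb v,\qquad\dot v=2\Rea\delta\xi .
\end{align*}
Here $\Theta=B(\xi)=0$. Lemma \ref{bochner} gives $\square|\xi|^2\leq0$, so $|\xi|\leq C$.

The forms $\pm2\xi$ also solve \eqref{xiflow} with $a=0$ and $\Theta=0$. By Proposition \ref{key} and the maximum principle, $R_{\pm2\xi}\geq-C$. In particular $\pm2\dot v\leq-\dot w+C$. Integrating in time finishes the proof.
\end{proof}

\section{The extension criterion}\label{ext}

\begin{proof}[Proof of Theorem \ref{criterion}]
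Since $\PP$ is open, $\tau<\tau^*$. We will show that $F$ is bounded. Throughout, $c$ and $C$ denote positive constants independent of $t<\tau$, and $C_\gl$ may depend in addition on a parameter $\gl\geq1$.

\emph{Step 1: the potentials.} Put $\hat\gw_t=\hat\gw+(\tau-t)\rho$, which lies in $[\gw_t]$. Its torsion $\hat T$ is that of $\hat\gw$, because $\rho$ is closed. Choose $r<\tau$ and $c_0>0$ so that $\hat\gw_t\geq2c_0h$ for $t\in[r,\tau]$. Write $\gw_r=\hat\gw_r-\HH\beta_r$, and on $[r,\tau)$ solve
\begin{align}\label{potentials}
\dot\beta=\del\delta\beta+\theta,\qquad\dot f=u+2\Rea\delta\beta,\qquad f|_{t=r}=0 .
\end{align}
This is the splitting of \cite[Proposition 3.9]{S16} in our notation. Differentiating in time and comparing with \eqref{flow} shows that
\begin{align*}
\gw_t=\hat\gw_t+\ii\,\del\delb f-\HH\beta .
\end{align*}
It follows that $T+B(\beta)=\hat T$. Taking the trace gives $\square f=u-n+\tr_g\hat\gw_t$. By the arithmetic--geometric mean inequality, $u\geq-n\log(\tr_gh/n)\geq-c_0\tr_gh-C$. Thus $\square f\geq c_0\tr_gh-C$, and the maximum principle gives
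\begin{align}\label{flower}
f\geq c_0F-C .
\end{align}

\emph{Step 2: a lower bound for $R_{\gl\beta}$.} Let
\begin{align*}
N(t)=1+\sup_{M\times[0,t]}F .
\end{align*}
Fix $t_1\in[r,\tau)$. In this step we work on $M\times[r,t_1]$ and write $N=N(t_1)$. By \eqref{hyp},
\begin{align}\label{source}
|\Lambda\hat T|\leq C\left(1+e^{-\psi}\sqrt{\tr_gh}\right).
\end{align}
Since $\psi\geq0$, Lemmas \ref{bochner} and \ref{xilemma} give
\begin{align*}
\square|\beta|^2\leq2|\Lambda\hat T||\beta|\leq|\beta|^2+C(1+\tr_gh).
\end{align*}
The maximum principle for $e^{-t}|\beta|^2-C(F+t)$ shows that $|\beta|^2\leq CN$.

The form $\gl\beta$ solves \eqref{xiflow} with $a=\gl>0$ and $\Theta=\gl\hat T$. By Proposition \ref{key},
\begin{align*}
\square R_{\gl\beta}\geq-2\gl|\Lambda\hat T|\left(|\zeta|+\gl|\beta|\right).
\end{align*}
We insert \eqref{source} and use the elementary inequalities
\begin{gather*}
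|\zeta|\leq N+N^{-1}|\zeta|^2,\qquad e^{-\psi}\sqrt{\tr_gh}\,|\zeta|\leq\tr_gh+e^{-2\psi}|\zeta|^2,\\
|\Lambda\hat T||\beta|\leq C(1+\tr_gh)+|\beta|^2 .
\end{gather*}
The result is
\begin{align}\label{Rineq}
\square R_{\gl\beta}\geq-C_\gl\left(N+\tr_gh+\left(e^{-2\psi}+N^{-1}\right)|\zeta|^2\right).
\end{align}
To absorb the last term, set $\Psi=-e^{-2\psi}-Ne^{-\psi/N}$, so that $-2N\leq\Psi\leq0$. We have $|\zeta|^2\leq C(q+|\del\psi|^2)$, and $\psi\leq C_1N$ by Lemma \ref{schwarz}. Hence
\begin{align*}
\square\Psi=e^{-2\psi}\left(2q+4|\del\psi|^2\right)+e^{-\psi/N}\left(q+N^{-1}|\del\psi|^2\right)\geq c\left(e^{-2\psi}+N^{-1}\right)|\zeta|^2 .
\end{align*}
Together with \eqref{Rineq}, this shows that $R_{\gl\beta}+C_\gl(\Psi+F+Nt)$ is a supersolution of the heat equation for a suitable $C_\gl$. By the maximum principle, $R_{\gl\beta}\geq-C_\gl N$ on $M\times[r,t_1]$, after enlarging $C_\gl$. No constant depends on $t_1$, so
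\begin{align}\label{Rlower}
R_{\gl\beta}(\cdot,t)\geq-C_\gl N(t)\qquad\text{for all }t\in[r,\tau).
\end{align}

\emph{Step 3: integration in time.} By \eqref{Rdef} and \eqref{Rlower}, $2\gl\Rea\delta\beta\leq-\dot w+C_\gl N(t)$. Also $u\leq C_1N(t)$ by Lemma \ref{schwarz}. So \eqref{potentials} gives
\begin{align*}
\dot f\leq-\gl^{-1}\dot w+C_\gl N(t).
\end{align*}
Integrate this at a fixed point of $M$, and use \eqref{flower} together with $-w\leq C_1(1+F)$. We obtain
\begin{align*}
c_0F(\cdot,t)\leq\frac{C_1}{\gl}F(\cdot,t)+C_\gl\left(1+\int_r^tN(s)\,ds\right).
\end{align*}
The constants $c_0$ and $C_1$ do not depend on $\gl$, so we may fix $\gl\geq2C_1/c_0$. Then $N(t)\leq C+C\int_r^tN(s)\,ds$, and $N$ is bounded by Gronwall's inequality. Lemma \ref{schwarz} and Theorem \ref{regularity} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{controlled}]
A holomorphic form $\alpha$ satisfies $\square|\alpha|^2\leq0$, by \cite[Lemma 4.3]{S16}. If $\pi$ is a holomorphic map into a Hermitian manifold $(Y,h_Y)$ of nonpositive bisectional curvature, the Schwarz lemma gives $\square\tr_g\pi^*h_Y\leq0$; see \cite[Lemma 6.2]{S16} and \cite[\S2]{FSV}. So every controlled form has bounded $g_t$-norm along the flow. If the maximal existence time were smaller than $\tau^*$, Theorem \ref{criterion} would extend the solution past it.
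\end{proof}

\begin{rmk}\label{example}
Let $S$ be a primary Kodaira surface with an invariant metric $\gw_S$. There is an invariant $(1,0)$-coframe with $d\varphi^1=0$ and $d\varphi^2=\varphi^1\wedge\bar\varphi^1$. Then $\del\gw_S$ is a constant multiple of $(\varphi^1\wedge\varphi^2)\wedge\bar\varphi^1$, which is controlled.

Let $(X,\kappa)$ be any compact K\"ahler manifold, and let $\gw_0$ be any pluriclosed metric on $X\times S$ in the class $[\kappa+\gw_S]$. For $t<\tau^*$, restriction to $X$ and \cite[Lemma 2.1]{S26} show that $[\kappa]-tc_1(X)$ contains a K\"ahler metric $\kappa_t$. The metrics $\kappa_t+\gw_S$ satisfy the hypothesis of Corollary \ref{controlled}. Thus Conjecture \ref{conj} holds for $\gw_0$.
\end{rmk}

\section{Maximal existence on surfaces}\label{surf}

\subsection{The positive cone}

In this subsection and the next, $M$ is a non-K\"ahler compact complex surface. It carries a nonzero $d$-exact positive $(1,1)$-current \cite[Theorem 7.1]{Lamari}. Let $\gamma_0$ be a smooth representative of the Bott--Chern class of this current. Then $\gamma_0$ is a real $d$-exact $(1,1)$-form, and $\int_M\gamma_0\wedge\gw>0$ for every pluriclosed metric $\gw$. We combine this with the following criterion, which was already used to study $\PP$ in \cite{ST2}.

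\begin{thm}[Buchdahl \cite{Buchdahl}]\label{buchdahl}
Let $\gw$ be a pluriclosed metric on a compact complex surface $M$. Let $\eta$ be a smooth real $\del\delb$-closed $(1,1)$-form such that $\int_M\eta^2>0$, $\int_M\eta\wedge\gw>0$, and $\int_E\eta>0$ for every irreducible curve $E$ with $E^2<0$. Then $\eta+\ii\,\del\delb p>0$ for some smooth real function $p$.
\end{thm}

\begin{lemma}\label{positive}
Let $\eta$ be a real $\del\delb$-closed $(1,1)$-form such that $\int_M\eta\wedge\gamma_0>0$, and $\int_E\eta>0$ for every irreducible curve $E$ with $E^2<0$. Then $[\eta]$ contains a pluriclosed metric $\hat\gw$ with $\del\hat\gw=\del\eta$. Moreover, formula \eqref{taustar} holds on $M$.
\end{lemma}

\begin{proof}
Since $\gamma_0$ is exact, it integrates to zero on curves, and
\begin{align*}
\int_M(\eta+A\gamma_0)^2=\int_M\eta^2+2A\int_M\eta\wedge\gamma_0 .
\end{align*}
So $\eta+A\gamma_0$ satisfies the hypotheses of Theorem \ref{buchdahl} for large $A$. Put $\hat\gw=\eta+A\gamma_0+\ii\,\del\delb p$. The two added terms are closed and Aeppli trivial.

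For the last claim take $\eta=\gw_0-t\rho$. Then $\int_M\eta\wedge\gamma_0=\int_M\gw_0\wedge\gamma_0>0$, and $\int_E\eta=\int_E\gw_0+2\pi t\,K_M\cdot E$. By adjunction, an irreducible curve with $E^2<0$ has $K_M\cdot E\geq0$ unless it is a $(-1)$-curve, in which case $K_M\cdot E=-1$. This gives \eqref{taustar}.
\end{proof}

\begin{prop}\label{closednear}
Let $D\subset M$ be a curve with negative definite intersection matrix. Then every class in $\PP$ contains a pluriclosed metric which is closed in a neighborhood of $D$.
\end{prop}

\begin{proof}
Let $\gw$ be a pluriclosed metric in the class. By Grauert's criterion \cite[Chapter III]{BHPV}, $D$ can be contracted to finitely many normal points. Let $U$ be the preimage of a Stein neighborhood of these points. The Grauert--Riemenschneider vanishing theorem \cite{GR} gives $H^1(U,K_M)=0$. Since $\del\gw$ is $\delb$-closed, we have $\del\gw=\delb\phi$ on $U$ for a smooth $(2,0)$-form $\phi$. Choose $\chi\in C_c^\infty(U)$ equal to $1$ near $D$.

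On a surface, $(2,0)$-forms are self-dual, so such a form is $\del^*$-closed exactly when it is holomorphic. The Hodge decomposition for $\del$ therefore gives $\chi\phi=\del\alpha+\phi_0$, with $\alpha$ a $(1,0)$-form and $\phi_0$ holomorphic. Put $\eta=\gw+\delb\alpha+\del\bar\alpha$. Then
\begin{align*}
\del\eta=\del\gw-\delb\del\alpha=\del\gw-\delb(\chi\phi),
\end{align*}
which vanishes near $D$. The forms $\eta$ and $\gw$ have the same integrals over curves and against $\gamma_0$, so Lemma \ref{positive} applies to $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

\begin{proof}[Proof of Theorem \ref{general}]
(1) On a surface, $\del\gw=\theta\wedge\gw$ and $q=|\theta|^2$. Integration by parts and $\del\delb\gw=0$ give, for every real function $p$,
\begin{align*}
\int_M\Delta p\,\gw^2=0,\qquad\int_M\IP{\theta,\del p}\gw^2=0 .
\end{align*}
Moreover $\int_M\tr_g\rho\,\gw^2=2\int_M\rho\wedge(\gw_0-t\rho)$ is bounded on $[0,\tau)$. Let $V=\int_M\gw^2$.

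Proposition \ref{key} with $\xi=0$ and $a=0$ gives $R_0\geq-C$. By \eqref{weq}, this says that $|\zeta|^2\leq\tr_g\rho-\Delta w+C$. Integrating,
\begin{align*}
\int_M\left(|\theta|^2+|\del\psi|^2\right)\gw^2=\int_M|\zeta|^2\gw^2\leq C(1+V).
\end{align*}
Using \eqref{weq} again, $\dot V=\int_M(2q-\tr_g\rho)\,\gw^2\leq C(1+V)$. So $V$ and $\int_M|T|^2\gw^2$ are bounded above.

For the lower bound, apply Proposition \ref{exact} to $\gamma_0$. Since $\gamma_0$ is exact, $\int_M\gamma_0\wedge\gw_t$ is a positive constant. Integrating by parts,
\begin{align*}
\int_M\gamma_0\wedge\gw_0=\int_M\HH\xi\wedge\gw_t\leq C\int_M|\xi||\theta|\,\gw_t^2\leq C\sqrt{V}.
\end{align*}

(2) By Proposition \ref{closednear}, the class $[\gw_0]-\tau c_1$ contains a metric $\hat\gw$ whose torsion $\hat T$ is supported in a compact set $K\subset M\setminus D$. Choose an $h$-unitary frame in which $g$ is diagonal, with eigenvalues $\mu_1,\mu_2$. Then
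\begin{align*}
|\hat T|_g^2=\frac{2}{\mu_1\mu_2}\sum_{l=1}^2\frac{|\hat T_{12\bar l}|^2}{\mu_l}\leq|\hat T|^2_h\,e^{-u}\tr_gh=|\hat T|_h^2\,e^{-w}\,e^{-2\psi}\tr_gh .
\end{align*}
By hypothesis $e^{-w}$ is bounded on $K\times[0,\tau)$. Hence \eqref{hyp} holds, and Theorem \ref{criterion} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
The K\"ahler case is \cite[Theorem 1.1]{S26}, and is also covered by Corollary \ref{controlled}. So assume that $M$ is not K\"ahler. Formula \eqref{taustar} was proved in Lemma \ref{positive}.

Let $\pi:M\to M_0$ be the blowdown to the minimal model. Its exceptional curve $D$ is negative definite, and may be empty. We claim that the first Chern class of $M_0$ vanishes in $H^2(M_0,\mathbb R)$. If $M_0$ is of class VII, then $b_2(M_0)=0$ by hypothesis. Otherwise the Enriques--Kodaira classification shows that $M_0$ is a Kodaira surface or a minimal properly elliptic surface, so $K_{M_0}^2=0$. Since $b_1$ is odd, the intersection form is negative definite on real $(1,1)$-classes \cite[Chapter IV]{BHPV}, and the claim follows.

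Choose a Hermitian metric $h_0$ on $M_0$, with Chern--Ricci form $\rho(h_0)$, and put
\begin{align*}
\gamma=\pi^*\rho(h_0),\qquad\mathcal J=\frac{\pi^*\gw_{h_0}^2}{\gw_h^2}.
\end{align*}
By the claim, $\gamma$ is $d$-exact. The function $\mathcal J\geq0$ is smooth and vanishes exactly on $D$. On $M\setminus D$ it satisfies $\ii\,\del\delb\log\mathcal J=\rho-\gamma$.

Suppose that the maximal existence time $\tau$ is smaller than $\tau^*$. Let $v$ be the function which Proposition \ref{exact} associates to $\gamma$. On $M\setminus D$, equation \eqref{weq} gives
\begin{align*}
\square\left(w+v-\log\mathcal J\right)=-\tr_g\rho+\tr_g\gamma+\tr_g(\rho-\gamma)=0 .
\end{align*}
The function $w+v-\log\mathcal J$ is bounded below at $t=0$. It tends to $+\infty$ at $D$, uniformly on compact time intervals. By the maximum principle it is bounded below on $(M\setminus D)\times[0,\tau)$. Proposition \ref{exact} now gives
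\begin{align*}
w\geq\log\mathcal J-v-C\geq\log\mathcal J+\tfrac12w-C,
\end{align*}
and therefore
\begin{align*}
w\geq2\log\mathcal J-C .
\end{align*}
So $w$ is bounded below on compact subsets of $M\setminus D$, uniformly for $t<\tau$. By Theorem \ref{general}(2) the solution extends past $\tau$, which is a contradiction.
\end{proof}

\begin{rmk}
The hypothesis on the minimal model is used only to make $\gamma$ exact, and thereby to bound $w$ from below. On a minimal class VII surface with $b_2>0$ one has $K_M^2=-b_2\neq0$, and we do not know how to obtain this bound. For $n\geq3$, Proposition \ref{exact} still bounds $w$ on finite time intervals whenever the real first Chern class vanishes. In those dimensions, however, a lower bound for $w$ does not by itself give \eqref{hyp}.
\end{rmk}

\end{document}
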